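\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\swapnumbers
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{equation}(\theequation)\ \textit{#1}\ }
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbf R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\oX}{\overline X}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\bb}[1]{[\![#1]\!]}
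\newcommand{\pp}[1]{(\!(#1)\!)}

\begin{document}
\title{\textbf{The Crepant Resolution Conjecture in All Genera}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent I prove that the Gromov--Witten theories of any two crepant resolutions of a projective variety, by manifolds or by orbifolds, agree in all genera after analytic continuation and a constant symplectic transformation. Neither semi-simplicity nor a torus action is assumed, and the necessary convergence is part of the conclusion. Under the hard Lefschetz condition the Frobenius manifolds themselves agree; this implies Ruan's hyperk\"ahler resolution conjecture. The proof exhibits both theories as the same factor in the Gromov--Witten theory of a birational cobordism.
\end{abstract}

\section*{Introduction}

Teleman's classification \cite{T} recovers a semi-simple Gromov--Witten theory from its genus zero part. One of its main uses is to compare targets: when two semi-simple quantum cohomologies are analytic continuations of each other, so are the full theories. For most targets, however, quantum cohomology has nilpotents everywhere, and the classification is silent. This paper treats the principal comparison problem of the subject without semi-simplicity.

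\para{The conjecture.} A singular projective variety $\oX$ may have several crepant resolutions. Examples are the two sides of a flop, or a Gorenstein orbifold and a crepant resolution of its coarse space. Ruan \cite{R} predicted that their quantum cohomologies are related by analytic continuation. Bryan and Graber \cite{BG} made this precise under a hard Lefschetz condition. In the general form \cite{CIT,CR}, a constant symplectic transformation $U$ should match Givental's Lagrangian cones after continuation, and its quantisation should match the total descendant potentials. Convergence is customarily assumed.

\para{Known cases.} Flops of threefolds \cite{LR} and simple flops \cite{ILLW} are known in all genera. In genus zero there are theorems for ordinary flops \cite{LLQW}, for wall-crossings of toric stacks and of complete intersections in them \cite{CIJ}, and for graph potentials under variation of GIT quotient \cite{GW}. Semi-simple examples have been lifted to all genera through the formula of Givental and Teleman \cite{CI,PT,DS}. These results use an explicit model of the birational map. McLean \cite{M} needs no model, but his theorem concerns the small quantum rings of Calabi--Yau manifolds. As far as I know, the general conjecture has been open even in genus zero.

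\para{Sources of the method.} The auxiliary space is a birational cobordism in the spirit of W\l odarczyk \cite{W}. Its analysis rests on Givental's use of localisation \cite{G}, extended to non-isolated fixed loci by Brown \cite{Br}. Equivariant deformation to the normal cone, with stationary phase at the fixed loci, is the method of Iritani's genus zero blow-up formula \cite{I}. Chang, Guo and Li \cite{CGL} study the quintic as a block in a larger equivariant theory. Regarding a potential as a wave function goes back to Witten \cite{Wi}; see also \cite{CI}.

\section{Summary of definitions and results}

\para{Conventions.} An \emph{orbifold} is a smooth, proper, connected Deligne--Mumford stack over $\C$ with projective coarse space and trivial generic stabiliser. Its Gromov--Witten theory is that of \cite{AGV}, with $\psi$-classes from the coarse curve. Write $H_X$ for Chen--Ruan cohomology; signs from odd classes are suppressed. \emph{Degree} means half the age-shifted degree, and $\deg z=1$. The space $H_X\pp z$ has the symplectic form $\Omega(f,g)=\operatorname{Res}_{z=0}(f(-z),g(z))\,dz$. Put $M^\dagger(z)=M^*(-z)$. An element $f(z)\in H_X\bb z$ is inserted in a correlator as $f(-\psi)$, so the dilaton shift is by $+z$.

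\para{Genus zero.} With dual bases $\phi_\alpha,\phi^\alpha$, let
\[
L_\tau\gamma=\gamma+\sum_{\beta,m,\alpha}\frac{Q^\beta}{m!}\Big\langle\gamma,\tau,\dots,\tau,\frac{\phi_\alpha}{z-\psi}\Big\rangle_{0,m+2,\beta}\phi^\alpha .
\]
Then $L_\tau^\dagger L_\tau=1$, $\ z\partial_\gamma L_\tau=L_\tau\circ(\gamma\star_\tau)$ and $L_\tau1=1+\tau/z+\cdots$. Givental's cone consists of the points $zL_\tau a$ with $a\in H_X\bb z$, and its tangent space there is $L_\tau H_X\bb z$ \cite{CG,Ts}.

\para{Higher genus.} Let the coefficient $a_0$ of $1$ in $a\in H_X\bb z$ be invertible. For $n\ge1$ and $2g-2+n>0$, put
\[
F_{g,n}(f_1,\dots,f_n)=\sum_{\beta,l,m}\frac{Q^\beta}{l!\,m!}\big\langle f_1,\dots,f_n,(za-z)^{\otimes l};\tau^{\otimes m}\big\rangle_{g,\beta},
\]
with $\psi$-classes pulled back from $\overline M_{g,n+l}$. The dilaton equation sums the dependence on $a_0$. The series
\[
Z_X(\tau,a)=\exp\sum\hbar^{g-1}F_{g,n}(t,\dots,t)/n!,\qquad t\in H_X\bb z,
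\]
is the ancestor potential at $\tau$, expanded about $za$ and normalised. An invertible $G:H_X\bb z\to H_{X'}\bb z$ with $G^\dagger G=1$ acts on such series by Givental's operator $\widehat G$, a sum over stable graphs \cite{G}.

\para{Crepant resolutions.}\label{dim} Let $\oX$ be a normal projective variety with $\Q$-Cartier canonical class. A \emph{crepant resolution} is a birational morphism $\pi:X\to\oX$ from an orbifold whose twisted sectors have age $\ge1$, such that $K_X=\pi^*K_{\oX}$. Manifolds and Gorenstein orbifolds meet the age condition.

From now on, Novikov variables $Q^d$ record only $d=\pi_*\beta$. The class $\beta$ survives in the factor $e^{\int_\beta\tau}$ of the divisor equation. The coefficient of $Q^d$ is thus an infinite series in the degree one part of $\tau$. It is a finite one in everything else: $c_1(X)\cdot\beta$ depends only on $d$, and even classes other than $1$ have degree $\ge1$. Precisely, let $\tau=\tau_1+y$, with $\tau_1$ of degree one and $y$ of degree $>1$ modulo formal parameters. The dimension axiom gives the following.
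\begin{enumerate}
\item[(a)] For each monomial in $Q$ and the formal parameters, the coefficients of $L_\tau$ and $F_{g,n}$ are polynomials in $y$, $a$ and $a_0^{-1}$, and that of $L_\tau$ lowers degrees by a bounded amount.
\item[(b)] When $Q$ and the formal parameters vanish, $L_{\tau_1}$ preserves degrees and $L_\tau-L_{\tau_1}$ raises them. Moreover $(H_X,\star_\tau)$ is then a \emph{local} algebra, augmented by restriction to a general point.
\end{enumerate}
By the \emph{coefficients of $X$ at $\tau_1$}, I mean those of $L_{\tau_1+y}$ and $\log Z_X(\tau_1+y,1)$, as series in $Q,z,\hbar,t$ and a formal variable $y\in H_X$.

\begin{thmone}
Let $X$ and $X'$ be crepant resolutions of $\oX$. There are relatively ample classes $A_i$ on $X$ and $A_i'$ on $X'$ $(1\le i\le\rho)$, a Zariski open set $\cU\subset(\C^\times)^\rho$, maps
\[
\tau(v)=\sum A_i\log v_i+\tau_0(v),\qquad \tau'(v)=-\sum A'_i\log v_i+\tau'_0(v^{-1})
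\]
into degree one, and a $\C[z^{\pm1}]$-linear isomorphism $U:H_X[z^{\pm1}]\to H_{X'}[z^{\pm1}]$, with the following properties.
\begin{enumerate}
\item[(i)] $\tau_0$ and $\tau_0'$ are convergent power series with untwisted constant terms. The coefficients of $X$ at $\tau(v)$ converge near $v=0$, and those of $X'$ at $\tau'(v)$ converge near $v=\infty$. All of them continue meromorphically to the universal cover of $\cU$.
\item[(ii)] $U$ is independent of all parameters. It preserves $\Omega$ and degrees, commutes with multiplication by $H^\bullet(\oX)$, and satisfies $U1=1+O(z^{-1})$.
\item[(iii)] There is an invertible formal substitution $y'=y'(y,Q)$, with meromorphic coefficients and $y'(0,0)=0$, such that, after continuation,
\[
G=(L'_{\tau'(v)+y'})^{-1}\,U\,L_{\tau(v)+y}
\]
has no negative powers of $z$, and for all $a$
\[
Z_{X'}(\tau'(v)+y',\,Ga)=\widehat G\,Z_X(\tau(v)+y,\,a).
\]
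\end{enumerate}
The $A_i$ may be prescribed, up to positive multiples and classes from $\oX$.
\end{thmone}

The first half of (iii) says that $U$ matches the cones. The second half is the identity $\cD_{X'}\propto\widehat U\cD_X$ between total descendant potentials, written in terms of ancestors so that each coefficient is a finite sum. If $X$ is a manifold and the $A_i$ span its N\'eron--Severi space, then $\tau(v)$ sweeps out all the exceptional Novikov variables. In that case (i) says that each generating series $\sum_{\pi_*\beta=d}\langle\cdots\rangle_{g,\beta}\,e^{\int_\beta\tau}$ converges near the large radius limit.

\begin{thmtwo}
Suppose that an ample class on $\oX$ satisfies hard Lefschetz on $H_X$ and $H_{X'}$. Then $G$ is a constant graded isometry $H_X\to H_{X'}$, and it is the linear part of the affine substitution $\tau+y\mapsto\tau'+y'$. After continuation, it identifies the big quantum products and the ancestor invariants of all genera.

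In particular, if $X$ is a holomorphic symplectic orbifold and the manifold $X'$ is a crepant resolution of its coarse space, then $H^\bullet_{CR}(X;\C)\cong H^\bullet(X';\C)$ as graded Frobenius algebras.
\end{thmtwo}

\begin{remark}
The first part is the conjecture of \cite{BG} in the form given in \cite{CIT}; the second is Ruan's hyperk\"ahler resolution conjecture. Some refinements are not addressed. I do not identify $U$ with a Fourier--Mukai transform, nor prove that the orbifold point is reached by setting exceptional Novikov variables equal to roots of unity. Nor do I treat $K$-equivalences which admit no common contraction.
\end{remark}

\para{Idea of proof.} We modify $\oX\times(\bP^1)^\rho$ to an orbifold $B$ with a torus action, having $X$ and $X'$ as fixed components at opposite corners. Localisation shows that each of the two theories is a \emph{factor} of the equivariant theory of $B$. At $Q=0$ both factors are local algebras. Each is detected by the general fibre $(\bP^1)^\rho$ of $B\to\oX$, and the two points in the quantum spectrum of $\bP^1$ are exchanged by monodromy. So, with suitable branches, the two factors \emph{coincide} in the non-equivariant limit.

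We know nothing about convergence for $B$, and we avoid the question. All Novikov variables of $B$, except $Q$ and those measuring contact with the two ends, are treated as constants, through an abstract embedding of fields $\Q\pp\vartheta\hookrightarrow\C$. What remains depends rationally on $v$. The continuation then comes from linear differential equations with rational coefficients.

\section{States and their factors}

We need a way to say that one theory is contained in another, with no information about the complement.

\para{States.} Let $H$ be a free module of finite rank over a $\Q$-algebra $k$, with a perfect symmetric pairing. A \emph{state} on $H$ is a series $Z=\exp\sum\hbar^{g-1}F_{g,n}(t,\dots,t)/n!$, summed over $n\ge1$ and $2g-2+n>0$. Each $F_{g,n}$ is a symmetric form on $H\bb z$ which vanishes when an argument is divisible by a high power of $z$. An element $f\in H\pp z$, with regular part $f_+$, acts on $Z\cdot k\bb{\hbar,t}$ by
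\[
\hat f=\hbar\,\partial_{f_+}+\Omega(f,t).
\]
Give $t$ weight $1$ and $\hbar$ weight $2$. Then $\hat f$ raises weights, so the Weyl algebra of $H\pp z$, completed by weight, acts. The annihilator $\Ann Z$ contains
\begin{equation}\label{ward}
W_f=\hat f-\sum\hbar^gF_{g,n+1}(f,t,\dots,t)/n!,\qquad f\in H\bb z,
\end{equation}
where the coordinates of $t$ are read as operators $\hat g$ with $g\in z^{-1}H[z^{-1}]$. Moving derivatives to the right, we reduce any element of the Weyl algebra to a function of $\hbar$ and $t$, modulo the closed left ideal generated by the $W_f$. So the $W_f$ generate $\Ann Z$. Givental's operator intertwines $\hat f$ with $\widehat{Gf}$, whence $\Ann(\widehat GZ)=G(\Ann Z)$.

\begin{definition}
Let $R:H'\bb z\to H\bb z$ be $k\bb z$-linear, with $R^\dagger R=1$; it embeds one Weyl algebra in the other. A state $Z'$ on $H'$ is a \emph{factor of $Z$ along $R$} if $R(\Ann Z')\subset\Ann Z$.
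\end{definition}

\begin{lemma}\label{factor}
\begin{enumerate}
\item[(i)] Being a factor is a system of polynomial identities in the coefficients of $R$, $Z$ and $Z'$.
\item[(ii)] These identities express each coefficient of $Z'$ as a universal polynomial in those of $R$ and $Z$.
\item[(iii)] If $Z',Z''$ are factors of $Z$ along $R',R''$, and $R'R'^\dagger=R''R''^\dagger$, then $Z''=\widehat GZ'$ with $G=R''^\dagger R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identities are the coefficients of $Z^{-1}R(W'_f)Z=0$. Take the part of weight $m$ and restrict to $t=Rt'$, where $\Omega(Rg,t)=\Omega(g,t')$. The coefficient of $\hbar^g$ contains $F'_{g,n+1}(f,t',\dots,t')/n!$, with $2g+n=m$. Every other form $F'$ which occurs has smaller weight or smaller genus. This proves (i) and (ii). In (iii), $G$ is invertible and $R'G^{-1}=R''$. So $\widehat GZ'$ is a factor of $Z$ along $R''$, and equals $Z''$ by (ii).
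\end{proof}

\para{Descendants.}\label{km} Let $\cD$ be the total descendant potential of a Gromov--Witten theory, possibly equivariant or twisted. Let $k$ be complete for an ideal $\mathfrak m$ containing the Novikov variables, and let $\tau\equiv0$ and $a\equiv1$ modulo $\mathfrak m$. A Laurent polynomial $f$ acts on $\cD\cdot k\bb{\hbar,t}$ by
\[
\hat f=\hbar\,\partial_{f_+}+\Omega(f,\,z+t-zL_\tau a).
\]
We say that these operators are \emph{centred} at $zL_\tau a$. They raise the filtration by weight, if $\mathfrak m$ is given weight $1$. The ancestor--descendant formula \cite{KM,G,CG} identifies this module with the one generated by $Z(\tau,a)$. It takes generator to generator, and the action of $f$ to that of $L_\tau^{-1}f$, expanded at $z=\infty$.

\section{The cobordism}

\begin{proposition}\label{cob}
There are an orbifold $B$ with an action of $T=(\C^\times)^\rho$, an invariant morphism $\pi:B\to\oX$, invariant effective divisors $D_i,D_i'$ which are Cartier on the coarse space, and an ample divisor $h$ on $\oX$, such that:
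\begin{enumerate}
\item[(i)] over a dense open subset of $\oX$, $B$ is the product with $(\bP^1)^\rho$, and $D_i,D_i'$ are the zero and the pole of the $i$th coordinate;
\item[(ii)] $D_i\cap D_i'=\emptyset$, and $D_i+h$, $D_i'+h$ are nef;
\item[(iii)] $\bigcap D_i=X$ has an invariant neighbourhood isomorphic to the total space of $\bigoplus A_i$, with $T$ scaling the summands and the $D_i$ as coordinate hyperplanes. The $A_i$ come from the coarse space, and $A_i+h$ is ample. The same holds for $X'=\bigcap D'_i$, with the inverse action.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose relatively ample line bundles $A_i$ on the coarse space $|X|$. After taking powers and twisting from $\oX$, we have $A_i=I_i\cO_{|X|}$, for ideals $I_i$ on $\oX$ whose blow-up is $|X|$. Twisting further, we may assume that their zero sets contain the locus over which $X$ or $X'$ differs from $\oX$. Choose $I'_i$ likewise. Let $B_0$ be the blow-up of $\oX\times(\bP^1)^\rho$ along the product of the ideals $J_i=I_i+(\zeta_i)$ and $J_i'=I'_i+(\zeta_i^{-1})$, where the $\zeta_i$ are the coordinates. Let $D_i$ be the divisor $\zeta_i=0$ minus the exceptional divisor of $J_i$, and define $D'_i$ similarly. Then $\cO(D_i)$ is a quotient of the pull-back of $J_i\otimes\cO_{\bP^1}(1)$. This gives (ii) for large $h$.

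Let $V\subset B_0$ be the open set on which each $\zeta_i$ is finite and $I_i$ generates $J_i\cO$. It contains $\bigcap D_i$. On $V$, the ideal $I_i\cO$ is invertible and $\zeta_i$ is a section of it. By the universal property of blow-ups, $V$ is the total space of $\bigoplus A_i$ over $|X|$. The corresponding set $V'$ meets $V$ only where all $I_i,I'_i$ are trivial. The total spaces over the stacks $X$ and $X'$ therefore glue to a smooth separated stack $B^\circ$ with coarse space $V\cup V'$.

We compactify $B^\circ$ as in \cite{Kr}. Its frame bundle is affine over $V\cup V'$ and carries an action of $\mathrm{GL}\times T$. Choose an equivariant coherent sheaf of generators and extend it to $B_0$. This gives an equivariant closure, projective over $B_0$, in which the frame bundle consists of $\mathrm{GL}$-stable points. Resolve singularities equivariantly, and perform Kirwan's canonical blow-ups \cite{Ki} until semi-stable points are stable. The quotient stack is an orbifold $B$ with a $T$-action and a birational map to $B_0$. Since $B^\circ$ is proper over $V\cup V'$, it is the whole preimage of that set.
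\end{proof}

Let $H_B$ be the equivariant Chen--Ruan cohomology, which is free over $\Q[\lambda]=\Q[\lambda_1,\dots,\lambda_\rho]$, and fix a homogeneous basis. Write
\[
\xi_i=D_i|_X=\lambda_i+A_i,\qquad d_i(\beta)=(D_i+h)\cdot\beta,\qquad d_i'(\beta)=(D_i'+h)\cdot\beta .
\]

\section{A fixed component is a factor}

In this section we keep the full Novikov ring of $B$. Let $s\in H_B$ and $b\in H_B\bb z$ be formal variables. Over $\Q(\lambda)$, the classes supported on $X$ form an orthogonal summand $H_X\subset H_B$, whose pairing is twisted by $\prod\xi_i^{-1}$. Denote by ``$\tw$'' the theory of $X$ twisted by the inverse equivariant Euler class of its normal bundle. Put
\[
F=L^B_s\big|_X:\ H_B\to H_X\bb{z^{-1}} .
\]

In a $T$-fixed stable map, a component which meets $X$ without mapping into it covers the closure of a fibre of some $A_i$, with some degree $k$. Call it an \emph{edge of type} $e=(i,k)$. Its coarse tangent line over $X$ has Chern class $w_e=\xi_i/k$. Since $D_i+h$ is nef, $k\le d_i(\beta)$.

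\begin{lemma}\label{poles}
Let $F_\beta$ be the part of $F$ of class $\beta$, at a fixed order in $s$. Then
\[
\prod_i\prod_{k=1}^{d_i(\beta)}(\xi_i+kz)\cdot F_\beta
\]
has entries in $\Q[\lambda,z^{\pm1}]$.
\end{lemma}

\begin{proof}
Use virtual localisation \cite{GP,L}. The marking which carries $1/(z-\psi)$ maps to $X$. Either it lies on a component mapping into $X$, and $\psi$ is nilpotent; or it ends an edge, and $\psi=-w_e$. So the product is a Laurent polynomial in $z$. Its expansion at $z=\infty$ has coefficients polynomial in $\lambda$, because $B$ is proper.
\end{proof}

From now on, $F$ is expanded at $z=0$. Unitarity of $L^B_s$ gives $FF^\dagger=1$.

\begin{proposition}\label{loc}
We have $F=L^{\tw}_{\sigma}K^{\tw}$ for some $\sigma\in H_X$ and some power series $K^{\tw}(z)$. The state $Z^{\tw}(\sigma,K^{\tw}(1+b))$ is a factor of $Z_B(s,1+b)$ along $(K^{\tw})^\dagger$.
\end{proposition}

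\begin{proof}
Work to a fixed order in the Novikov variables, so that finitely many types $e$ occur. Let $\mathcal Y$ be the sum of the localisation contributions of all fixed maps, connected or not, with no component mapping into $X$. A marking over $X$ which ends an edge of type $e$ is given an independent insertion $\eta_e\in H_X$; markings elsewhere are given $t$. Cut an arbitrary fixed map at the nodes which join edges to components in $X$. Each such node contributes the twisted diagonal divided by $w_e-\psi$. The localisation formula therefore reads $\cD_B=\mathsf P\,\cD^{\tw}$, where
\[
\mathsf P\,\mathcal F=\exp\Big(\hbar\sum_{e,\alpha}\partial^{\eta_e}_{\phi^\alpha}\,\partial^{t'}_{\phi_\alpha/(w_e+z)}\Big)\big(\mathcal Y\cdot\mathcal F(t')\big)\Big|_{t'=t|_X,\ \eta_e=t|_X(w_e)} .
\]

Let $g=g_++g_-$ be a Laurent polynomial with values in $H_X$. Differentiating $\mathsf P\mathcal F$ along $g_+$ differentiates in $t'$ along $g_+$, and in each $\eta_e$ along $g_+(w_e)$. Also, $\Omega(g,\phi/(w_e+z))=-(g_-(w_e),\phi)$. Hence the uncentred operators $\hat g=\hbar\partial_{g_+}+\Omega(g,z+t)$ of the two theories satisfy
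\[
\hat g\,\mathsf P-\mathsf P\,\hat g=\hbar\sum_e\partial^{\eta_e}_{g(w_e)}\mathsf P ,
\]
the derivatives being taken before substitution. So $\mathsf P$ intertwines $\hat g$ whenever $g$ is divisible by $\prod_e(z-w_e)$. Call such $g$ \emph{admissible}. They are $z$-adically dense in $H_X\pp z$. By Lemma~\ref{poles}, $(L_s^B)^{-1}g=F^\dagger g$ is then a Laurent polynomial, so that its expansions at $0$ and $\infty$ agree.

To any fixed order, $\cD^{\tw}$ involves finitely many variables. In its equations \eqref{ward} we may thus replace each element of $H_X\pp z$ by an admissible approximation, and the resulting equations hold for $\cD_B$. Their limit $\hbar\to0$ says that the $X$-component of any point on the cone of $B$, expanded at $z=0$, lies on the twisted cone. So $zF(1+b)$ lies on that cone. The derivatives $F\gamma=z\partial_\gamma F1$ are tangent to it at $zF1$, whence $F=L^{\tw}_\sigma K^{\tw}$.

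Centre the operators at $zL^B_s(1+b)$ and $zF(1+b)$, respectively. For admissible $g$, this subtracts the same constant on both sides. By \eqref{km}, $g$ acts on the two ancestor modules through $(L^{\tw}_\sigma)^{-1}g$ and $F^\dagger g=(K^{\tw})^\dagger(L_\sigma^{\tw})^{-1}g$. Density gives the inclusion of annihilators.
\end{proof}

\para{Removing the twist.}\label{qrr} Let $\Gamma=\prod_i\Gamma(\xi_i)$, where, omitting the index,
\[
\Gamma(\xi)=\xi^{1/2}\exp\Big(\frac{\xi\log(\xi/\lambda)-\xi+\lambda}{z}+\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac z\xi\Big)^{2m-1}\Big).
\]
This is Stirling's series, and $\Gamma(\xi+z)=\Gamma(\xi)(\xi+z)/\lambda$. The quantum Riemann--Roch theorem \cite{CG,Ts} states that $\cD^{\tw}\propto\widehat\Gamma\cD_X$, where the Novikov variable of class $\beta$ in $\cD_X$ is multiplied by $\prod\lambda_i^{-A_i\cdot\beta}$. In ancestor terms, $\Gamma^{-1}L^{\tw}_\sigma=L_\tau G$ with $G$ a power series in $z$, and $Z_X(\tau,Ga)=\widehat GZ^{\tw}(\sigma,a)$. The theorem is formal in the parameters of the twisting class; \eqref{dim} allows us to give them their present values.

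\section{The non-equivariant limit}

\para{Variables.} Give a curve class $\beta$ on $B$ the weight
\[
\vartheta^{\omega\cdot\beta}\,Q^{\pi_*\beta}\prod p_i^{\,d_i(\beta)}p_i'^{\,d'_i(\beta)} .
\]
Here $\omega$ is an ample divisor on the coarse space, corrected by a combination of the $D_i'+h$ so as to vanish on the general fibre. The coefficient of a monomial in $Q,p,p'$ in any invariant of $B$ then lies in $\Q[\lambda]\pp\vartheta$. We regard this as a subring of $\K\bb\lambda$, where $\K=\Q\pp\vartheta$.

For each index $i$, usually omitted, let $x=\lambda+\cdots$ be the root of $x(x-\lambda)=pp'$, and put
\[
v=p/x,\qquad w=pp'/x^2,\qquad r=x(1+w),\qquad u=r-\lambda-\lambda\log(x/\lambda).
\]
Thus $\lambda=x(1-w)$, $p=vx$ and $p'=wx/v$. Define
\[
\Phi=\Theta^{-1}F,\qquad \Theta=\prod_i\Gamma(\xi_i)\,e^{u_i/z}(\lambda_i/x_i)^{A_i/z}.
\]
The last two factors of $\Theta$ are absorbed by the string and divisor equations. So Proposition~\ref{loc} and \eqref{qrr} give
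\begin{equation}\label{main}
\begin{gathered}
\Phi=L_\tau K,\qquad K\text{ a power series in }z,\qquad KK^\dagger=1,\\
Z_X(\tau,K(1+b))\text{ is a factor of }Z_B(s,1+b)\text{ along }K^\dagger .
\end{gathered}
\end{equation}
Here a class $\beta$ on $X$ has weight $\vartheta^{\omega\cdot\beta}Q^{\pi_*\beta}\prod v_i^{A_i\cdot\beta}(p_ip_i')^{h\cdot\beta}$.

We want to set $\lambda=0$, that is, $w=1$. Let $\bR^\circ\subset\K\bb\lambda[\lambda^{-1/2}]\bb{p,p'}$ be the ring of power series in $v,x,p'$ with coefficients in $\K[w,(1+w)^{-1/2}]$, and let $\bR=\bR^\circ[x^{-1/2}]$. The invariants of $B$ lie in $\bR^\circ$.

\begin{lemma}\label{bessel}
There are $c_j$, for $j\in\mathbb N^\rho$, independent of $p$ and without poles in $\lambda$, such that
\[
\Phi=\sum_jc_j\,v^j\prod_i\cG_i(A_i+j_iz).
\]
Here $\cG(\eta)=r^{-1/2}\big(1+\sum_{k\ge1}\cG^{(k)}\big)$, where $\cG^{(k)}$ is homogeneous of degree $k$ in $\eta,z$ and lies in $x^{-k}\Q[w,(1+w)^{-1}][\eta,z^{\pm1}]$.
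\end{lemma}

\begin{proof}
By Lemma~\ref{poles}, $F=\sum_dp^dI_d/\prod_i\prod_{k\le d_i}(\xi_i+kz)$, with $I_d$ free of poles in $\lambda$. Define $c_j$ by $\sum p^dI_d=e^{\sum p_ip_i'/z}\sum c_jp^j$. The coefficient of $c_j$ in $F$ is then a product over $i$ of the series
\[
\frac{p^j\,\mathcal B(\xi+jz)}{\prod_{k=1}^j(\xi+kz)},\qquad
\mathcal B(\xi)=\sum_{l\ge0}\frac{(pp')^l}{l!\,z^l\prod_{k=1}^l(\xi+kz)} .
\]
Debye's expansion of the Bessel function \cite[\S10.41(ii)]{N} gives, as a formal identity with $\varrho=\sqrt{\xi^2+4pp'}$,
\[
\frac{\mathcal B(\xi)}{\Gamma(\xi)}=\varrho^{-1/2}\exp\Big(\frac1z\Big(\varrho-\lambda-\xi\log\frac{\xi+\varrho}{2\lambda}\Big)\Big)\sum_{k\ge0}P_k(\xi^2/\varrho^2)\,(z/\varrho)^k ,
\]
where the $P_k$ are rational polynomials and $P_0=1$. Put $\xi=\lambda+\eta$ and expand in $\eta$. The numerator of the exponent has value $u$ and derivative $\log(\lambda/x)$ at $\eta=0$, and its second derivative is $-1/\varrho$. All further derivatives are polynomials in $\xi/\varrho$ and $1/\varrho$. So the right side is $e^{u/z}(\lambda/x)^{\eta/z}\cG(\eta)$, with $\cG$ as described. Take $\eta=A+jz$ and use the functional equation of $\Gamma$.
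\end{proof}

\begin{proposition}\label{integral}
As series in $z,Q,s,b$, all the quantities in \eqref{main} have coefficients in $\bR$. At $Q=s=0$, the class $\tau$ has degree $\ge1$, and its degree one part $\tau_1$ lies in the ideal $(v)\bR^\circ$.
\end{proposition}

\begin{proof}
Set $Q=s=0$ first. Curves through a general point of $X$ stay in a fibre $(\bP^1)^\rho$. So $F1$ restricts there to the $J$-function $\prod\mathcal B(\lambda_i)$, and $\Phi1$ restricts to the power series $\prod\cG_i(0)$ in $z$. But $L_\tau K1$ restricts to $e^{\tau^0/z}$ times a unit power series, where $\tau^0$ is the unit component of $\tau$. Hence $\tau^0=0$.

Now \eqref{dim} applies. For each monomial in $Q$ and $s$, the values of $\Phi$ have degree bounded below, and for the trivial monomial the bound is $0$. (Degree refers here to $H_X$ and $z$ only.) The factors $\cG$ are units of degree $\ge0$, so induction on $j$ gives the same bounds for $c_j$. By Lemma~\ref{bessel}, each graded piece of $\Phi$ has bounded poles in $x$, and so lies in $\bR$.

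A curve with $\pi_*\beta=0$ and all $d_i(\beta)=0$ which meets $X$ lies in every $D_i$. It therefore lies in $X$, and is constant. So at $Q=s=0$ we have $c_01=1$, and the degree zero part of $\Phi1$ is $\prod r_i^{-1/2}$ times an element of $1+(v)\bR^\circ$. With $a=K1$, that part also equals $a_0(1+\tau_1/z+\cdots)$. Thus $a_0$ is a unit of $\bR$, and $\tau_1\in(v)\bR^\circ$. The series defining the coefficients of $X$ at $\tau_1$ therefore converge $v$-adically in $\bR^\circ$.

The rest of $\tau$ is found recursively: first by degree at $Q=s=0$, and then by order in $Q,s$. If $\tilde\tau$ is the approximation already found and $\delta$ the next correction, then
\begin{equation}\label{newton}
\text{the coefficient of }z^{-1}\text{ in }L_{\tilde\tau}^{-1}\Phi1\text{ is }\delta\star a(0),\text{ to leading order.}
\end{equation}
Since $a(0)$ is a unit of the local algebra, $\delta$ has coefficients in $\bR$. By \eqref{dim}(a), so do $L_\tau$, $K=L_\tau^{-1}\Phi$ and the state of $X$.
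\end{proof}

\para{Summing the Novikov series.} The field $\K$ has characteristic zero and the cardinality of the continuum. \emph{Choose an embedding of fields $\K\hookrightarrow\C$}, and write $e^c$ for the image of $\vartheta$. No continuity is asked of it: the sums over powers of $\vartheta$ are already elements of $\K$, and all remaining infinite sums are formal in other variables.

On substituting $p'=wx/v$, an element of $\bR$ takes the unique form $\sum c_{n,k}(w)v^nx^k$, with $c_{n,k}\in\K[w,(1+w)^{-1/2}]$. Hence $w_i\mapsto1$, $x_i\mapsto\eps$ defines a ring homomorphism
\[
\bR\to\C\bb v[v^{-1}]\pp{\eps^{1/2}},\qquad \lambda_i\mapsto0,\quad p_i\mapsto\eps v_i,\quad p_i'\mapsto\eps/v_i .
\]
It respects $v$-adic limits in $\bR^\circ$. By Lemma~\ref{factor}(i), it preserves \eqref{main}. Apply it, and rescale $Q^d$ by $\eps^{-2\rho h\cdot d}$. The theory of $B$ becomes non-equivariant, with coefficients in $\C[v^{\pm1}]\pp\eps$. Finally, absorb $c\omega+\sum A_i\log v_i$ into $\tau$, so that $X$ has the Novikov variables of \eqref{dim}, and
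\[
\Psi:=e^{(c\omega+\sum A_i\log v_i)/z}\,\Phi=L_\tau K .
\]

Do the same at the other end, exchanging $p$ with $p'$ and $v$ with $v^{-1}$. This yields $\Psi'=L'_{\tau'}K'$, and \emph{the same} specialisation of the theory of $B$.

\begin{lemma}\label{odes}
Let $\star$ be the product of $B$ at $s$, and $E$ its Euler vector. Both $\Psi$ and $\Psi'$ satisfy
\begin{align*}
z\partial_\gamma\Psi&=\Psi\circ\gamma\star, &
zv_i\partial_{v_i}\Psi&=\Psi\circ(D_i-D_i')\star,\\
(z\partial^Q_h+h)\Psi&=\Psi\circ h\star, &
(z\eps\partial_\eps+2\rho\eps)\Psi&=\Psi\circ{\textstyle\sum}(D_i+D_i')\star,
\end{align*}
\[
\Big(z\partial_z+\deg+\frac\rho2-\frac{c_1(\oX)+2\rho\eps}{z}\Big)\Psi=\Psi\circ\Big(\deg-\frac{E\star}z\Big).
\]
Here $\partial_\gamma$ differentiates in $s$, and $\partial_h^QQ^d=(h\cdot d)Q^d$.
\end{lemma}

\begin{proof}
Restrict to $X$ the quantum differential, divisor and homogeneity equations of $L^B_s$, and conjugate by $\Theta$. The fields $\partial_\gamma$, $\partial^Q_h$ and $p\partial_p-p'\partial_{p'}=v\partial_v$ kill $\Theta$, which gives the first three equations. For the others, one computes for each factor of $\Theta$ that
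\[
(p\partial_p+p'\partial_{p'})\log\Theta=\frac{2wx}{z}\Big(1-\frac Ar\Big),\qquad
(z\partial_z+\lambda\partial_\lambda+\deg)\log\Theta=\frac12-\frac{2wx}{z}\Big(1-\frac Ar\Big).
\]
At $w=1$ the first expression is $(2\eps-A)/z$, the field $p\partial_p+p'\partial_{p'}$ becomes $x\partial_x$, and $\lambda\partial_\lambda$ vanishes. It remains to use $D_i|_X=A_i$, $D'_i|_X=0$ and $c_1(B)|_X=c_1(\oX)+\sum A_i$. The equations are symmetric in the two ends.
\end{proof}

\section{Continuation in genus zero}

For a non-zero polynomial $\Delta(v)$, put $\cO_\Delta=\C[v^{\pm1},\Delta^{-1}]$. Call a series in $z,Q,s$ \emph{rational} if its coefficients lie in $\cO_\Delta\pp{\eps^{1/2}}$, for a single $\Delta$. We will enlarge $\Delta$ finitely many times, and then take $\cU=\{\Delta\ne0\}$.

\begin{proposition}\label{proj}
The projectors $K^\dagger K=\Psi^\dagger\Psi$ and $K'^\dagger K'=\Psi'^\dagger\Psi'$ are the expansions, at $v=0$ and $v=\infty$, of the same rational series $P$.
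\end{proposition}

\begin{proof}
Write $K^\dagger K=\sum P_nz^n$. The first equation of Lemma~\ref{odes} gives
\begin{equation}\label{module}
K(0)\circ(\gamma\star)=(\partial_\gamma\tau\star_\tau)\circ K(0).
\end{equation}
By this identity and its adjoint, $P_0$ commutes with all $\gamma\star$. So $P_0=e\star$ for an idempotent $e$.

Set $Q=s=0$. The algebra of $X$ is local, so each $\gamma\star$ has a single eigenvalue $\chi(\gamma)$ on the image of $P_0$. Thus $e$ is the primitive idempotent belonging to a character $\chi$. By \eqref{module}, $\chi(\gamma)$ is the ratio of the restrictions of $K(0)\gamma$ and $K(0)1$ to a general point of $X$. It therefore factors through restriction to the general fibre, which is a surjective homomorphism of quantum rings
\[
H_B\to QH\big((\bP^1)^\rho\big)=\textstyle\bigotimes_i\C\pp\eps[y_i]/(y_i^2-\eps^2),\qquad D_i,D_i'\mapsto y_i .
\]
Before specialisation, $FD_i'=zp_i'\partial_{p_i'}F1$, so $\chi(D_i')=p'_i\partial_{p'_i}u_i=w_ix_i$. Hence $\chi$ is the character $y_i\mapsto\eps$. This description is the same at both ends. The algebra and $\chi$ are defined over the fraction field of $\C[v^{\pm1}]\bb\eps$, and hence so is $e$. Its unique idempotent lift to all orders in $Q,s$ is then rational too.

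The first equation of Lemma~\ref{odes} also gives $z\partial_\gamma P=[P,\gamma\star]$. Taking $\gamma=e$, we get $[P_{n+1},P_0]=\partial_eP_n$. This determines the blocks of $P_{n+1}$ which are off-diagonal for $P_0$, and $P^2=P$ determines the diagonal blocks. The recursion introduces no denominators, and is the same at both ends.
\end{proof}

The equation in $v$ has a pole at $z=0$, so it does not directly control the coefficients of $\Psi$. The next lemma removes the pole.

\begin{lemma}\label{lattice}
Let $\mathcal K\subset\mathcal L$ be fields with commuting derivations and the same constants $\mathcal C$. Let $Y\in\mathrm{GL}_k(\mathcal L\pp y)$, with each $Y^{-1}\partial Y$ defined over $\mathcal K\pp y$. Then $C\,Y\,M\in\mathrm{GL}_k(\mathcal L\bb y)$ for some $C\in\mathrm{GL}_k(\mathcal C\pp y)$ and some matrix $M$ over $\mathcal K[y^{\pm1}]$.
\end{lemma}

\begin{proof}
The vectors $m\in\mathcal K\pp y^k$ with $Ym\in\mathcal L\bb y^k$ form a lattice, which is stable under $\partial+Y^{-1}\partial Y$. Let $M$ be a basis; we may truncate it to Laurent polynomials. The connection matrices of $YM$ have no pole in $y$. The rows of $YM$ span a $k$-dimensional space over $\mathcal C\pp y$. Choose a basis of its integral vectors. Their reductions modulo $y$ solve the reduced system and are independent over $\mathcal C$, hence also over $\mathcal L$.
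\end{proof}

Fix a general ray towards $0$ in $\cU$ and one towards $\infty$, with lifts to the universal cover $\widetilde\cU$.

\begin{proposition}\label{holo}
Every coefficient of $\Psi$, as a series in $\eps,z,Q,s$, converges near $v=0$ and extends holomorphically to $\widetilde\cU$. The same holds for $\Psi'$ near $v=\infty$.
\end{proposition}

\begin{proof}
The equations in $s$ and $Q$ reduce us to $Q=s=0$. The coefficients lie in $\Lambda=\C\bb v[v^{-1},\log v]$. Choose columns of $P$ which form a basis of its image, and let $Y$ be their image under $\Psi$. Then $Y$ is square and invertible. After enlarging $\Delta$, the matrices $Y^{-1}\Psi$ and $Y^{-1}\partial_{v_i}Y$ are rational.

Apply Lemma~\ref{lattice} with $y=z$, over the field $\bigcup_\Delta\cO_\Delta\pp{\eps^{1/2}}$. Apply it again to the reduction modulo $z$, with $y=\eps^{1/2}$, over $\C(v)$. After these constant and rational changes of basis, and a last enlargement of $\Delta$,
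\[
\partial_{v_i}Y=YC_i,\qquad C_i\text{ over }\cO_\Delta\bb{\eps^{1/2}}+z\,\cO_\Delta\pp{\eps^{1/2}}\bb z ,
\]
and the coefficient $Y_{00}$ of $z^0\eps^0$ is invertible. Each coefficient of $Y$, together with finitely many earlier ones, therefore solves a block triangular linear system over $\cO_\Delta$. All diagonal blocks equal the system of $Y_{00}$.

On a general line through $v=0$, that system has the fundamental solution $Y_{00}$, made of formal Laurent series and logarithms. So it has a regular singularity at $0$. The same is then true of the block triangular systems, and their formal solutions converge. Thus each coefficient of $\Phi$ converges on a general line, and hence near $0$, by Hartogs' theorem on formal power series. The linear systems continue it to $\widetilde\cU$.
\end{proof}

\begin{proposition}\label{U}
On $\widetilde\cU$, the matrix $U=\Psi'\Psi^\dagger$ satisfies $U\Psi=\Psi'$ and has the properties in Theorem~1(ii).
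\end{proposition}

\begin{proof}
We have $\Psi\Psi^\dagger=1$, $\Psi'\Psi'^\dagger=1$ and $\Psi^\dagger\Psi=\Psi'^\dagger\Psi'$. So $U\Psi=\Psi'$, and $U^\dagger$ is inverse to $U$. By Lemma~\ref{odes}, $U$ is independent of $s$, $v$ and $\eps$. Its coefficient of $Q^d$ is killed by $z(h\cdot d)+\operatorname{ad}h$, which is invertible for $d\neq0$; so $U$ is independent of $Q$.

At $Q=0$ every curve maps to a point of $\oX$. Hence $\Psi$, $\Psi'$ and $U$ commute with $H^\bullet(\oX)$. The last equation of Lemma~\ref{odes} now says that $U$ preserves degrees, so it is a Laurent polynomial in $z$. The restriction to a general point is detected by the point class of $\oX$, and $\Psi1$, $\Psi'1$ have the same restriction $\prod\cG_i(0)$. So $U1=1+O(z^{-1})$.
\end{proof}

\section{Continuation in all genera}

Call a series \emph{continuable} if its coefficients converge near $v=0$ and extend meromorphically to $\widetilde\cU$. Everything said for $X$ holds equally for $X'$ near $v=\infty$.

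\begin{proposition}\label{allgenus}
The series $\tau$, $L_\tau$, $K$ and $Z_X(\tau,a)$ are continuable. On $\widetilde\cU$, the matrix $G=(L'_{\tau'})^{-1}UL_\tau$ is a power series in $z$, and $Z_{X'}(\tau',Ga)=\widehat GZ_X(\tau,a)$.
\end{proposition}

\begin{proof}
To each order in $Q,s$, there is exactly one matrix $N=1+O(z^{-1})$, polynomial in $z^{-1}$, for which $N\Phi$ has no pole at $z=0$; and then $N\Phi=K$. Existence is \eqref{main}, and uniqueness holds because $K$ has the right inverse $K^\dagger$. This is a finite linear system with continuable coefficients. By Cramer's rule, and because a formal power series which is a quotient of convergent ones converges, $N$ is continuable. Hence so are $L_\tau$, $\tau$ and $K$.

By \eqref{main} and Lemma~\ref{factor}(ii), each coefficient of $Z_X(\tau,K(1+b))$ is a polynomial in those of $K$ and the invariants of $B$. The latter are rational, so this state is continuable, and it remains a factor on $\widetilde\cU$. We have $G=K'K^\dagger$. Proposition~\ref{proj} and Lemma~\ref{factor}(iii) now give the stated identity for $a=K(1+b)$. These $a$ fill a formal neighbourhood of $K1$. By \eqref{dim}(a) all coefficients are rational functions of $a$, so both conclusions extend to all $a$.
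\end{proof}

\para{Proof of Theorem 1.} It remains to remove $\eps$. At $Q=s=0$, write $\tau=\tau_1+y_*$, with $\tau_1$ of degree one and $y_*$ of degree $>1$. By Proposition~\ref{integral}, $\tau_1$ has no pole in $\eps$, although $y_*$ may. Define $\tau(v)=\tau_1|_{\eps=0}$. It has the form stated, with constant term $c\omega|_X$. Define $\tau'_1$, $y'_*$ and $\tau'(v)$ likewise.

By \eqref{module}, $\partial_\gamma\tau\star K(0)1=K(0)\gamma$, so $s\mapsto\tau$ is a submersion. Derivatives in $\tau$ are thus combinations of derivatives in $s$, and the full Taylor expansions of $L$ and $Z_X$ about $\tau_1+y_*$ are continuable. By \eqref{dim}(a), the coefficients of $X$ at $\tau_1$ are obtained from these by finite Taylor sums. They are power series in $\eps$, whose constant terms are the coefficients of $X$ at $\tau(v)$. This proves (i). Part (ii) is Proposition~\ref{U}.

Restrict $s$ to a slice on which $y=\tau-\tau_1-y_*$ is a formal coordinate. Proposition~\ref{allgenus} then gives (iii), over Laurent series in $\eps$, for the base points $\tau_1+y_*$ and $\tau'_1+y_*'$. Now conjugate by the grading operator $\mu^{\deg}$, which commutes with $U$. By the dimension axiom, this multiplies the degree $k$ components of $\tau$ and $\tau'$ by $\mu^{k-1}$. It also rescales $Q$ and $\hbar$, in the same way for $X$ and $X'$. Take for $\mu$ a high power of $\eps$. We may then assume that $y_*$ and $y_*'$ vanish at $\eps=0$.

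The expansions of $L,L',Z_X,Z_{X'}$ about these base points now have no poles in $\eps$. Neither has $G$ at $y=Q=0$, nor its inverse $G^\dagger$. The reduction of that matrix modulo $\eps$ preserves degrees, so it takes $1$ to a non-zero scalar. The series $y'(y,Q)$ is determined by the vanishing of the coefficient of $z^{-1}$ in $G1$, through the recursion \eqref{newton}. That recursion divides only by the unit $(G1)(0)$. Hence $y'$ and $G$ have no poles in $\eps$, and we may set $\eps=0$ in the identity. By symmetry, the substitution is invertible. \qed

\para{Proof of Theorem 2.} Write $U=\sum U_kz^{-k}$, so that $U_k$ raises degrees by $k$. Each $U_k$ commutes with the Lefschetz operator. It is therefore a highest weight vector, of weight $2k$, in the $\mathfrak{sl}_2$-module $\operatorname{Hom}(H_X,H_{X'})$, and vanishes for $k<0$. So $G$ is a series in $z^{-1}$ with constant term $U_0$. As it has no negative powers of $z$, $G=U_0$. Thus
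\[
UL_{\tau+y}=L'_{\tau'+y'}U_0,\qquad U_01=1 .
\]
Applied to $1$, this gives $\tau'+y'=U_0(\tau+y)+U_11$. Differentiating in $y$ shows that $U_0$ matches the quantum products. For constant $G$ the operator $\widehat G$ is the linear change of variables, so Theorem~1(iii) matches the ancestor invariants.

Let $X$ be holomorphic symplectic. The age of each sector is half its codimension, so hard Lefschetz holds on $H_X$. The resolution $X'$ is symplectic, hence semi-small \cite{Ka}, so hard Lefschetz holds on $H_{X'}$ as well \cite{CM}. The invariants of $X'$ in non-zero classes vanish \cite{KL}. Set $Q=y=0$. Then $U_0$ carries the continuation of $\star_{\tau(v)}$ to the cup product of $X'$, so $\star_{\tau(v)}$ is constant in $v$. As $v\to0$ the twisted part of $\tau(v)$ vanishes, and $\star_{\tau(v)}$ tends to the Chen--Ruan product. \qed

\begin{thebibliography}{LLQW}\small
\bibitem[AGV]{AGV} D.~Abramovich, T.~Graber, A.~Vistoli: Gromov--Witten theory of Deligne--Mumford stacks. \emph{Amer.\ J.\ Math.} \textbf{130} (2008)
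\bibitem[Br]{Br} J.~Brown: Gromov--Witten invariants of toric fibrations. \emph{Int.\ Math.\ Res.\ Not.} (2014)
\bibitem[BG]{BG} J.~Bryan, T.~Graber: The crepant resolution conjecture. \emph{Proc.\ Sympos.\ Pure Math.} \textbf{80} (2009)
\bibitem[CM]{CM} M.~de Cataldo, L.~Migliorini: The hard Lefschetz theorem and the topology of semismall maps. \emph{Ann.\ Sci.\ \'Ecole Norm.\ Sup.} \textbf{35} (2002)
\bibitem[CGL]{CGL} H.-L.~Chang, S.~Guo, J.~Li: Polynomial structure of Gromov--Witten potential of quintic 3-folds. \emph{Ann.\ of Math.} \textbf{194} (2021)
\bibitem[CG]{CG} T.~Coates, A.~Givental: Quantum Riemann--Roch, Lefschetz and Serre. \emph{Ann.\ of Math.} \textbf{165} (2007)
\bibitem[CI]{CI} T.~Coates, H.~Iritani: A Fock sheaf for Givental quantization. \emph{Kyoto J.\ Math.} \textbf{58} (2018)
\bibitem[CIJ]{CIJ} T.~Coates, H.~Iritani, Y.~Jiang: The crepant transformation conjecture for toric complete intersections. \emph{Adv.\ Math.} \textbf{329} (2018)
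\bibitem[CIT]{CIT} T.~Coates, H.~Iritani, H.-H.~Tseng: Wall-crossings in toric Gromov--Witten theory I. \emph{Geom.\ Topol.} \textbf{13} (2009)
\bibitem[CR]{CR} T.~Coates, Y.~Ruan: Quantum cohomology and crepant resolutions: a conjecture. \emph{Ann.\ Inst.\ Fourier} \textbf{63} (2013)
\bibitem[DS]{DS} A.~D\"anzer, Y.~Schuler: Gromov--Witten theory of the local model of the standard flop. arXiv:2611.01260
\bibitem[G]{G} A.~Givental: Gromov--Witten invariants and quantization of quadratic Hamiltonians. \emph{Mosc.\ Math.\ J.} \textbf{1} (2001)
\bibitem[GW]{GW} E.~Gonz\'alez, C.~Woodward: A wall-crossing formula for Gromov--Witten invariants under variation of GIT quotient. arXiv preprint (2012)
\bibitem[GP]{GP} T.~Graber, R.~Pandharipande: Localization of virtual classes. \emph{Invent.\ Math.} \textbf{135} (1999)
\bibitem[I]{I} H.~Iritani: Quantum cohomology of blowups. arXiv preprint (2023)
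\bibitem[ILLW]{ILLW} Y.~Iwao, Y.-P.~Lee, H.-W.~Lin, C.-L.~Wang: Invariance of Gromov--Witten theory under a simple flop. arXiv:0804.3816
\bibitem[Ka]{Ka} D.~Kaledin: Symplectic singularities from the Poisson point of view. \emph{J.\ Reine Angew.\ Math.} \textbf{600} (2006)
\bibitem[KL]{KL} Y.-H.~Kiem, J.~Li: Localizing virtual cycles by cosections. \emph{J.\ Amer.\ Math.\ Soc.} \textbf{26} (2013)
\bibitem[Ki]{Ki} F.~Kirwan: Partial desingularisations of quotients of nonsingular varieties and their Betti numbers. \emph{Ann.\ of Math.} \textbf{122} (1985)
\bibitem[KM]{KM} M.~Kontsevich, Yu.~Manin: Relations between the correlators of the topological sigma-model coupled to gravity. \emph{Comm.\ Math.\ Phys.} \textbf{196} (1998)
\bibitem[Kr]{Kr} A.~Kresch: On the geometry of Deligne--Mumford stacks. \emph{Proc.\ Sympos.\ Pure Math.} \textbf{80} (2009)
\bibitem[LLQW]{LLQW} Y.-P.~Lee, H.-W.~Lin, F.~Qu, C.-L.~Wang: Invariance of quantum rings under ordinary flops III. \emph{Camb.\ J.\ Math.} \textbf{4} (2016)
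\bibitem[LR]{LR} A.-M.~Li, Y.~Ruan: Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds. \emph{Invent.\ Math.} \textbf{145} (2001)
\bibitem[L]{L} C.-C.~M.~Liu: Localization in Gromov--Witten theory and orbifold Gromov--Witten theory. \emph{Handbook of Moduli} II (2013)
\bibitem[M]{M} M.~McLean: Birational Calabi--Yau manifolds have the same small quantum products. \emph{Ann.\ of Math.} \textbf{191} (2020)
\bibitem[N]{N} \emph{NIST Handbook of Mathematical Functions}. Cambridge University Press, 2010
\bibitem[PT]{PT} R.~Pandharipande, H.-H.~Tseng: Higher genus Gromov--Witten theory of $\mathrm{Hilb}^n(\C^2)$ and CohFTs associated to local curves. \emph{Forum Math.\ Pi} \textbf{7} (2019)
\bibitem[R]{R} Y.~Ruan: The cohomology ring of crepant resolutions of orbifolds. \emph{Contemp.\ Math.} \textbf{403} (2006)
\bibitem[T]{T} C.~Teleman: The structure of 2D semi-simple field theories. \emph{Invent.\ Math.} \textbf{188} (2012)
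\bibitem[Ts]{Ts} H.-H.~Tseng: Orbifold quantum Riemann--Roch, Lefschetz and Serre. \emph{Geom.\ Topol.} \textbf{14} (2010)
\bibitem[Wi]{Wi} E.~Witten: Quantum background independence in string theory. arXiv preprint (1993)
\bibitem[W]{W} J.~W\l odarczyk: Birational cobordisms and factorization of birational maps. \emph{J.\ Algebraic Geom.} \textbf{9} (2000)
\end{thebibliography}
\end{document}
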